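\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Prop}[Lemma]{Proposition}
\newtheorem{Thm}[Lemma]{Theorem}
\newtheorem{Cor}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Lemma]{Definition}
\newtheorem{Rk}[Lemma]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Id}{\mathrm{Id}}
\renewcommand{\Re}{\operatorname{Re}}
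\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\jap}[1]{\langle #1\rangle}

\begin{document}

\title{Existence of Eightfold Quasipatterns in the Faraday Wave Problem for the Free--Surface Navier--Stokes Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Quasipatterns are ordered states whose rotational symmetry is incompatible with any lattice. In fluids they were discovered in the Faraday experiment, where a layer of liquid is shaken vertically. They have since been constructed for model equations and for steady convection, but their existence for the equations of that experiment has remained open. Here we prove that the three dimensional free--surface Navier--Stokes equations, with surface tension and periodically modulated gravity, have exact time--periodic solutions which are quasiperiodic in space and have eightfold symmetry. These bifurcate from almost every nondegenerate subharmonic neutral point of the flat state, along a set of amplitudes which has density one at zero. Nondegeneracy is a condition on the linear problem alone, and we verify it for sinusoidal forcing at every depth when the viscosity is small. The proof starts from an analyticity theorem, free of small divisors, for a viscous counterpart of the quasiperiodic Dirichlet--Neumann operator.
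\end{abstract}

\section{Introduction}
\label{Sec:Intro}

When a layer of liquid is shaken vertically with enough force, its flat surface gives way to standing waves \cite{Faraday}. The linear theory of this instability is classical, both without \cite{BU} and with \cite{KT} viscosity, and the nonlinear stability of the flat state has been established for weak forcing \cite{ATWY}. The experiment has become one of the main testing grounds for the theory of pattern formation, in part because it is where \textit{quasipatterns} were discovered. Christiansen, Alstr{\o}m \& Levinsen \cite{CAL} observed standing waves with eightfold symmetry, and Edwards \& Fauve \cite{EF} produced twelvefold ones. No periodic pattern has these symmetries, and it is natural to ask whether the equations of fluid motion have such solutions at all.

Amplitude equations account for many of the observations \cite{ZV,CV}. However, the wave vectors generated by a quasipattern are dense in the plane, so the expansions behind these equations contain small divisors, and they appear to diverge \cite{RR}. For the Swift--Hohenberg equation, Iooss \& Rucklidge \cite{IR10} built approximate quasipatterns and Braaksma, Iooss \& Stolovitch \cite{BIS} built exact ones (see also \cite{IR22}). The result closest to ours is that of Braaksma \& Iooss \cite{BI}, who treated steady B\'enard--Rayleigh convection under a transversality assumption. These theorems concern steady states of semilinear problems on fixed domains. Melbourne, Rademacher, Rink \& Zelik \cite{MRRZ} avoid small divisors by solving initial value problems with quasicrystalline data, which does not yield steady or time--periodic states. For the Faraday problem itself we know only of formal constructions, such as that of Argentina \& Iooss \cite{AI} for a thin film model.

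In this work we construct exact eightfold quasipatterns for the full free--surface Navier--Stokes equations. Their surface has the form
\[
\eta(x,t)=2\eps\,\zeta(t)\sum_{l=1}^4\cos(k_l\cdot x)+O(\eps^2),
\]
where the unit vectors $\pm k_l$ form a regular octagon and $\zeta$ is a neutral mode with twice the period of the forcing. Theorem~\ref{Thm:Main} provides such solutions for any viscosity, depth, and multi--frequency forcing for which $\zeta$ is simple and three integrals formed from it are nonzero. It holds for almost every surface tension, and for a set of amplitudes $\eps$ with density one at zero. For sinusoidal forcing and small viscosity we check these hypotheses, so the result is then unconditional (Corollary~\ref{Cor:Main}).

Our starting point is an idea of Nicholls, Wilkening \& Zhao \cite{NWZ}, who showed that the Dirichlet--Neumann operator for Laplace's equation is analytic with respect to quasiperiodic deformations of the boundary. They lift the problem to a torus, flatten the domain, and estimate the Taylor coefficients recursively as in \cite{NR}. No small divisor appears, because their elliptic estimate measures smoothness only in the physical directions and is uniform as the wave vector tends to zero. We apply this to time--periodic viscous flow. The outcome is a scalar equation for $\eta$ whose Taylor coefficients are bounded holomorphic functions of the wave vectors, with no loss of derivatives.

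We solve this equation by a Newton scheme of Craig--Wayne--Bourgain type \cite{CW,Bourgain}, and meet three obstacles. First, the linearization is not self--adjoint, and the wave vectors are fixed by symmetry, so they cannot serve as parameters as they do in the work of Wang \cite{Wang}. We use instead Cartan's estimate together with a sublinear bound on the number of resonant sites, a strategy due to Bourgain, Goldstein \& Schlag \cite{BGS}. Our count is a version of Jarn\'{\i}k's argument \cite{Jarnik}, and our use of one--sided inverses is in the spirit of Berti \& Bolle \cite{BB}. Second, translation invariance and conservation of mass produce five neutral long--wave modes which no change of parameters removes. We find the exact order to which they make the relevant determinant vanish. Third, we need a certain cubic coefficient to be nonzero, and it is very complicated \cite{CV}. We continue it analytically to large imaginary surface tension, where only the curvature contributes at leading order.

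We proceed as follows. We state the governing equations in \S~\ref{Sec:FWP} and restate them on the surface in \S~\ref{Sec:SO}. In \S~\ref{Sec:Anal} we prove analyticity, by way of a change of variables (\S~\ref{Sec:COV}), suitable norms (\S~\ref{Sec:Spaces}), and an elliptic estimate (\S~\ref{Sec:Ell}). In \S~\ref{Sec:Bif} we study the neutral modes, the perturbation expansion, and its small divisors. In \S~\ref{Sec:Exist} we set up the Newton scheme (\S~\ref{Sec:Newton}), treat the long waves (\S~\ref{Sec:Long}), and use a recursive lemma (\S~\ref{Sec:Recur}) to obtain the measure estimates (\S~\ref{Sec:Meas}) which give the existence theorem (\S~\ref{Sec:Main}). The estimates for the Stokes system and the lattice point count are proven in Appendices~\ref{App:Ell} and~\ref{App:Count}.

\section{The Faraday Wave Problem}
\label{Sec:FWP}

An incompressible fluid of unit density and viscosity $\nu>0$ occupies the domain
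\[
\{(x,y)\in\R^2\times\R\ |\ -h<y<\eta(x,t)\},\qquad 0<h<\infty .
\]
We choose units in which the pattern has wavenumber one and the forcing has period $\pi$. In the frame of the container gravity equals $g+f\phi(t)$. Here $g>0$, $f$ is the forcing amplitude, and $\phi$ is a real $\pi$--periodic trigonometric polynomial of mean zero, for instance $\cos 2t$. Let $V=(V_\parallel,V_3)$ be the velocity, $\DD V$ its symmetric gradient, $q$ the pressure less its hydrostatic part, and $\mathbf n=(-\nabla_x\eta,1)$. The governing equations are
\begin{subequations}
\label{Eqn:NS}
\begin{align}
&\partial_tV+V\cdot\nabla V-\nu\Delta V+\nabla q=0,\quad \Div V=0, && -h<y<\eta, \label{Eqn:NS:a}\\
&V=0, && y=-h, \label{Eqn:NS:b}\\
&(2\nu\DD V-q)\mathbf n=-\varpi\,\mathbf n, && y=\eta, \label{Eqn:NS:c}\\
&\partial_t\eta=V\cdot\mathbf n, && y=\eta,
\end{align}
where, with surface tension $\sigma>0$,
\begin{equation}
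\label{Eqn:varpi}
\varpi=\varpi(\eta):=(g+f\phi)\eta-\sigma\Div_x\Big[\frac{\nabla_x\eta}{\sqrt{1+|\nabla_x\eta|^2}}\Big].
\end{equation}
\end{subequations}
Throughout, $C$ and $c$ are positive constants which may change from line to line.

\subsection{Quasipatterns}
\label{Sec:QP}

Let $K\in\R^{4\times2}$ have the rows $k_l=(\cos\frac{(l-1)\pi}4,\sin\frac{(l-1)\pi}4)$, and set
\[
\xi_p=K^\top p,\qquad |p|=|p_1|+\dots+|p_4|,\qquad p\in\Z^4 .
\]
We look for surfaces
\begin{equation}
\label{Eqn:QP}
\eta(x,t)=\tilde\eta(Kx,t)=\sum_{p\in\Z^4}\sum_{n\in\Z}\hat\eta_{p,n}\,e^{i(\xi_p\cdot x+nt)},
\end{equation}
whose envelope $\tilde\eta(\alpha,t)$ is $2\pi$--periodic in all five variables.

\begin{Def}
An \textit{eightfold quasipattern} is a real function \eqref{Eqn:QP} with analytic envelope which is invariant under rotation of $x$ by $\pi/4$, and whose coefficients with $|p|=1$ are not all zero.
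\end{Def}

Such a function has no spatial period, since $k_l\cdot x\in2\pi\Z$ for all $l$ forces $x=0$. We need the following arithmetic facts.

\begin{Lemma}
\label{Lemma:Arith}
We have $|\xi_p|\ge|p|^{-1}$ for $p\ne0$, and $\big||\xi_p|^2-1\big|\ge|p|^{-2}$ for $|p|\ge2$. If $\det(\xi_p,\xi_{p'})\neq0$ then $|\det(\xi_p,\xi_{p'})|\ge(2|p||p'|)^{-1}$.
\end{Lemma}
\begin{proof}
Both $\sqrt2\det(\xi_p,\xi_{p'})$ and
\[
|\xi_p|^2=\textstyle\sum_l p_l^2+\sqrt2\,(p_1p_2+p_2p_3+p_3p_4-p_1p_4)
\]
lie in $\Z[\sqrt2]$, and the last formula shows that $|\xi_p|\in\{0,1\}$ only for $|p|\le1$. Their conjugates arise, up to sign, by changing the signs of the second and fourth components of $p$ and $p'$. The product of a nonzero element of $\Z[\sqrt2]$ with its conjugate is a nonzero integer, and $|\xi_p|\le|p|$.
\end{proof}

\section{The Surface Operator}
\label{Sec:SO}

As Craig \& Sulem \cite{CS} did for ideal fluids, we eliminate the bulk unknowns. For this we regard $\varpi$ as a datum which is independent of $\eta$.

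\begin{Def}
Given small $\eta$ and $\varpi$ of the form \eqref{Eqn:QP}, let $V$ be the small, time--periodic, laterally quasiperiodic solution of \eqref{Eqn:NS:a}--\eqref{Eqn:NS:c} constructed in \S~\ref{Sec:Anal}. The \textit{flux} and the \textit{surface operator} are
\[
\cQ(\eta,\varpi)=\int_{-h}^{\eta}V_\parallel\,dy,\qquad
\cG(\eta,\varpi)=-V\cdot\mathbf n\big|_{y=\eta}=\Div_x\cQ(\eta,\varpi).
\]
\end{Def}

The Faraday wave problem then becomes the scalar equation
\begin{equation}
\label{Eqn:F}
\cF(\eta):=\partial_t\eta+\cG(\eta,\varpi(\eta))=0 .
\end{equation}

\section{Analyticity of the Surface Operator}
\label{Sec:Anal}

We follow the plan of \cite{NWZ}, but we estimate one interaction of plane waves at a time and allow complex wave vectors. A \textit{wave of frequency $(\xi,n)$}, with $\xi\in\C^2$ near $\R^2$ and $n\in\Z$, is $e^{i(\xi\cdot x+nt)}$ times an amplitude which may depend on $y$. We identify a wave with its amplitude, and write $\jap\xi=(1+\xi\cdot\xi)^{1/2}$.

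\subsection{Change of Variables}
\label{Sec:COV}

We use a flattening of Beale's type \cite{Beale}, which preserves incompressibility. Extend $\eta$ to $\bar\eta(x,y',t)$, $-h\le y'\le0$, by multiplying each wave by $(1+y'/h)e^{\jap\xi y'}$, and set
\[
y=y'+\bar\eta,\qquad J=1+\partial_{y'}\bar\eta,\qquad v_\parallel=JV_\parallel,\qquad v_3=V_3-V_\parallel\cdot\nabla_x\bar\eta .
\]
The derivatives $\nabla_x,\partial_t,\partial_y$ become $\nabla_x-J^{-1}\nabla_x\bar\eta\,\partial_{y'}$, $\partial_t-J^{-1}\partial_t\bar\eta\,\partial_{y'}$, $J^{-1}\partial_{y'}$. We split \eqref{Eqn:NS:c} into its tangential part, which does not contain $q$, and $2\nu|\mathbf n|^{-2}\mathbf n\cdot\DD V\mathbf n-q=-\varpi$. Dropping primes, \eqref{Eqn:NS:a}--\eqref{Eqn:NS:c} become
\begin{subequations}
\label{Eqn:Stokes}
\begin{align}
&\partial_tv-\nu\Delta v+\nabla q=F,\quad\Div v=0, && -h<y<0,\\
&v=0, && y=-h,\\
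&(2\nu\DD v-q)e_3=H, && y=0,
\end{align}
\end{subequations}
with $H=H'-\varpi e_3$, while
\begin{equation}
\label{Eqn:GQ}
\cG=-v_3|_{y=0},\qquad \cQ=\int_{-h}^0v_\parallel\,dy .
\end{equation}
We need only the structure of $F$ and $H'$. Both vanish to second order in $(v,q,\eta)$. Each is a finite sum of terms, and each term is a function of $\nabla\bar\eta$, analytic at zero, times a monomial. The monomials in $H'$ are formed from
\begin{equation}
\label{Eqn:List1}
v,\quad\nabla v,\quad\nabla\bar\eta,\quad\nabla^2\bar\eta .
\end{equation}
Those in $F$ may also contain $\partial_t\bar\eta$, $\nabla\partial_t\bar\eta$, and at most one factor from
\begin{equation}
\label{Eqn:List2}
\partial_tv,\quad\nabla^2v,\quad\nabla q,\quad\nabla^3\bar\eta .
\end{equation}

\subsection{Function Spaces}
\label{Sec:Spaces}

With a frequency $(\xi,n)$ we associate the weights
\[
a=1+|\xi|,\qquad b=1+|\xi|+|n|^{1/2},\qquad W=(\jap\xi+|n|)\jap\xi^{3/2}.
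\]
Writing $\|\cdot\|$ for the norm of $L^2(-h,0)$, we measure waves by
\begin{gather*}
[v,q]=b^2\|v\|+b\|\partial_yv\|+\|\partial_y^2v\|+a\|q\|+\|\partial_yq\|,\qquad [\eta]=|W\eta|,\\
[F,H]=\|F\|+b^{1/2}|H|,\qquad[\varpi]=b^{1/2}|\varpi| ,
\end{gather*}
and sums of waves by the sum of these quantities.

\begin{Lemma}
\label{Lemma:Algebra}
Let $s\ge2$. Applied to $s$ waves $(v,q,\eta)$ with $[v,q]+[\eta]\le1$, the $s$--linear parts of $F$, $H'$, and the curvature term in \eqref{Eqn:varpi} produce a wave with $[F,H]\le C^s$.
\end{Lemma}
\begin{proof}
Use $\sup|w|^2\le C\|w\|\|w\|_{H^1}$, $a^2b^{1/2}+a|n|+a^{5/2}\le C|W|$, and $\|e^{\jap\xi y}\|\le Ca^{-1/2}$. The factors \eqref{Eqn:List1} are then bounded by $Cb^{-1/2}$ uniformly in $y$, the factors $\partial_t\bar\eta$ and $\nabla\partial_t\bar\eta$ are bounded by $C$, and the factors \eqref{Eqn:List2} are bounded by $C$ in $L^2$. The weight $b$ of a sum of frequencies is at most the product of the individual weights.
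\end{proof}

\subsection{Elliptic Estimate}
\label{Sec:Ell}

The next two results are proven in Appendix~\ref{App:Ell}. As in \cite{NWZ}, it is essential that the constant does not degenerate as $\xi\to0$.

\begin{Thm}
\label{Thm:Ell}
There are $\delta,C_e>0$, depending only on $\nu$ and $h$, such that for waves $F,H$ of any frequency with $|\Im\xi|<\delta$, the problem \eqref{Eqn:Stokes} has a unique solution of that frequency, and
\[
[v,q]\le C_e[F,H].
\]
The solution operator is holomorphic in $\xi$.
\end{Thm}

For real $\xi$ with $|\xi|=\kappa$, let $m(\kappa,n)=-v_3(0)$, where $v$ is the solution with $F=0$ and $H=-e_3$. Thus $\cG(\eta,\varpi)=m\varpi$ to first order. The function $m$ is analytic and even in $\kappa$, $m(0,n)=0$, and $m(\kappa,-n)=\overline{m(\kappa,n)}$.

\begin{Lemma}
\label{Lemma:m}
We have $|m|\le C/b$, and $\Re m>0$ for $\kappa>0$. Moreover:
\begin{enumerate}
\item[(a)] $m(\kappa,0)=m_0\kappa^2+O(\kappa^4)$ with $m_0>0$.
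\item[(b)] For every $C_1$ there is $c>0$ such that $\Re m\ge c/\kappa$ if $\kappa\ge1$ and $|n|\le C_1\kappa$.
\item[(c)] $D_n(\kappa):=in/m(\kappa,n)$ satisfies $\Re D_n\le-n^2/(\kappa\tanh\kappa h)$ and $|D_n|\le C(\kappa)n^2$.
\item[(d)] $D_1(1)\to-\coth h$ as $\nu\to0$.
\end{enumerate}
\end{Lemma}

\subsection{Analyticity of the Surface Equation}
\label{Sec:AnalEq}

\begin{Thm}
\label{Thm:Anal}
Let $(f,g,\sigma)$ range over a bounded subset of $\C^3$. Then $\cF(\eta)=\sum_{r\ge1}\cF_r(\eta,\dots,\eta)$, where the $\cF_r$ are symmetric $r$--linear maps with the following property. Applied to waves of amplitudes $1/W(\xi^l,n^l)$ and frequencies $(\xi^l,n^l)$, $1\le l\le r$, with $\sum|\Im\xi^l|<\delta$, the map $\cF_r$ gives
\[
\jap\xi^{-3/2}\sum_{n'\text{ even},\ |n'|\le Cr}c_{r,n'}\,e^{i(\xi\cdot x+(n+n')t)},\qquad
(\xi,n)=\sum_l(\xi^l,n^l),\qquad |c_{r,n'}|\le C^r .
\]
The $c_{r,n'}$ are holomorphic in the $\xi^l$ and polynomial in $(f,g,\sigma)$. The same is true of the flux. If $[\eta]$ is small, the corresponding series for $(v,q)$ converges and solves \eqref{Eqn:Stokes}.
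\end{Thm}
\begin{proof}
Write $U=(v,q,\eta)=\sum U_r$, with $U_r$ of degree $r$ in $\eta$. The first term solves \eqref{Eqn:Stokes} with $F=0$ and $H=-(g+f\phi+\sigma\,\xi\cdot\xi)\eta\,e_3$. For $r\ge2$ the last component of $U_r$ vanishes, and the others solve \eqref{Eqn:Stokes} with data
\[
\sum_{s=2}^r\ \sum_{r_1+\dots+r_s=r}(F_s,H_s)(U_{r_1},\dots,U_{r_s}),
\]
where $F_s,H_s$ are the $s$--linear parts of $F,H$. This defines $U_r$ as an $r$--linear map. Every wave vector which occurs is a partial sum of the $\xi^l$, so Theorem~\ref{Thm:Ell} applies. Let $z_r$ be the supremum of the norm of $U_r$ over the waves in the statement. By Lemma~\ref{Lemma:Algebra},
\[
z_1\le C,\qquad z_r\le\sum_{s=2}^rC^s\sum_{r_1+\dots+r_s=r}z_{r_1}\cdots z_{r_s}.
\]
Hence the $z_r$ are majorized by the Taylor coefficients of the analytic solution $z(\eps)$ of $z=C\eps+C^2z^2/(1-Cz)$ with $z(0)=0$, and they grow at most geometrically. By \eqref{Eqn:GQ} we have $a^{3/2}(|\cG|+|\cQ|)\le C[v,q]$, and also $a^{3/2}|n\eta|\le C[\eta]$. The shifts $n'$ come from at most $r$ factors of $\phi$. It remains to symmetrize.
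\end{proof}

With $\varpi$ as an independent input, the same proof gives $\cG=m\varpi+\cG_2+\cG_3+\cdots$, where the $\cG_r$ are bounded multilinear maps of the pair $(\eta,\varpi)$ which do not depend on $(f,g,\sigma)$.

From now on we multiply the Fourier coefficients of surfaces by $W$, and those of values of $\cF$ by $\jap\xi^{3/2}$. A surface \eqref{Eqn:QP} is then a sequence $u$ indexed by \textit{sites} $X=(p,n)\in\Z^5$. With $|X|=|p|+|n|$ and unit sequences $\delta_X$, we define for sequences and matrices
\[
\|u\|_{\rho,X}=\sum_{X'}e^{\rho|X'-X|}|u_{X'}|,\qquad\|u\|_\rho=\|u\|_{\rho,0},\qquad
\|A\|_\rho=\sup_X\|A\delta_X\|_{\rho,X},
\]
so that $\|Au\|_{\rho,X}\le\|A\|_\rho\|u\|_{\rho,X}$. We write $|u|_\infty$ for the supremum norm, and $u_p$, $A_{pp'}$ for the blocks obtained by letting $n$ vary. Let $A(\theta)$ be the matrix of $\sum_rr\cF_r(\cdot,\eta,\dots,\eta)$ acting on the waves of frequencies $(\theta+\xi_p,n)$. In particular $A(0)=\partial_u\cF$.

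We call $u$ \textit{symmetric} if the surface is real, invariant under the symmetry group of the octagon, and $u_X=0$ for odd $|X|$. For holomorphic families, reality is required at real values of the parameters. Theorem~\ref{Thm:Anal} and the invariances of \eqref{Eqn:NS} give the following, uniformly for $0\le\rho\le2$, small $\|u\|_\rho$, and $|\Im\theta|<\delta$.
\begin{itemize}
\item[(A1)] $\cF$, $A(\theta)$, and $A(\theta)^\top$ are bounded and holomorphic in $(u,f,g,\sigma,\theta)$ for the norms $\|\cdot\|_\rho$.
\item[(A2)] $A(\theta)_{p+p'',p'+p''}=A(\theta+\xi_{p''})_{pp'}$.
\item[(A3)] $\cF$ preserves symmetry. For symmetric $u$, $A(\theta)$ preserves the parity of $|X|$, and $A(-\theta)=\cI A(\theta)\cI$, where $\cI$ replaces $p$ by $-p$.
\item[(A4)] (Mass.) The block $\cF_{p=0}$ is the time derivative of the mean of $\eta$. Also $(A(\theta)\psi)_{X=0}=\theta\cdot\cQ'(\theta)\psi$, where $\cQ'(\theta)$, the normalized linearized flux at $X=0$, is holomorphic and bounded for $|\cdot|_\infty$.
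\item[(A5)] (Translations in $\alpha$.) $A(0)(p_lu)=p_l\cF(u)$ and $\cQ'(0)(p_lu)=0$ for $1\le l\le4$.
\end{itemize}

\section{Bifurcation from the Flat State}
\label{Sec:Bif}

\subsection{Neutral Modes}
\label{Sec:Neutral}

Fix $g_*>0$ and $f_*\in\R$, and put $g=g_*-\sigma$. At $u=0$ and $f=f_*$ the matrix $A(\theta)$ is block diagonal, with blocks $L(\theta+\xi_p)$. For $\kappa=|\xi|>0$ the block $L(\xi)$ is the normalized form of $m\cL(\kappa)$, where
\[
\cL(\kappa)=D(\kappa)+g_*+\sigma(\kappa^2-1)+f_*\phi(t)
\]
and $D(\kappa)$ is the Fourier multiplier in $t$ with symbol $D_n(\kappa)$. This is the Floquet problem of \cite{KT}. By Lemma~\ref{Lemma:m}(c), $\cL(\kappa)$ has compact resolvent, and the Fourier coefficients of its null vectors decay faster than any exponential. Note that $\cL(1)$ does not depend on $\sigma$.

\begin{Def}
\label{Def:Neutral}
We call $(\nu,h,\phi,g_*,f_*)$ a \textit{nondegenerate subharmonic neutral point} if the kernel of $\cL(1)$ on $2\pi$--periodic functions is spanned by one real function $\zeta$, with $\zeta(t+\pi)=-\zeta(t)$, and
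\[
\mu_1=\int_0^{2\pi}\zeta^\dagger\zeta\,dt,\qquad
\mu_2=\int_0^{2\pi}\zeta^\dagger\phi\,\zeta\,dt,\qquad
\mu_3=\int_0^{2\pi}\zeta^\dagger\zeta^3\,dt
\]
are nonzero. Here $\zeta^\dagger$ is real and spans the kernel of the adjoint. If $\phi$ is even then one can take $\zeta^\dagger(t)=\zeta(-t)$.
\end{Def}

\begin{Prop}
\label{Prop:Cos}
There is an absolute constant $c>0$ with the following property. Let $\phi=\cos2t$, $h>0$, and $0<|g_*-\coth h|<c$. Then for all small $\nu>0$ there is an $f_*>0$ which gives a nondegenerate subharmonic neutral point.
\end{Prop}
\begin{proof}
The equation is $(D_n+g_*)\zeta_n+\frac f2(\zeta_{n-2}+\zeta_{n+2})=0$. By Lemma~\ref{Lemma:m}(c), $|D_n+g_*|\ge\frac12\max(1,n^2)$ for $|n|\ne1$. So for small $f$ the even modes vanish, and eliminating $|n|\ge3$ leaves
\[
\begin{pmatrix}z&f/2\\f/2&\bar z\end{pmatrix}\begin{pmatrix}\zeta_1\\\zeta_{-1}\end{pmatrix}=0,
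\qquad z=z_0+O(f^2),\quad z_0=D_1(1)+g_* .
\]
By Lemma~\ref{Lemma:m}(d), $z_0$ tends to the small nonzero real number $g_*-\coth h$. Thus $|z|=f/2$ has a root $f_*\in(0,4|z_0|)$. There the kernel is spanned by $\zeta=\cos(t+\beta)+O(f_*)$ with $e^{-2i\beta}=-z/|z|$, so $|\cos2\beta|\ge1/2$. Finally, $(\mu_1,\mu_2,\mu_3)=\pi(\cos2\beta,\frac12,\frac34\cos2\beta)+O(f_*)$.
\end{proof}

For the rest of the paper we fix a point as in Definition~\ref{Def:Neutral}. We now record how to invert $L(\xi)$ when $\sigma$ is in a compact subinterval of $(0,g_*)$. Bounds on inverses of these blocks refer to the weight $\rho=2$ and hold also for the transposes.

We have $|in+m(g+\sigma\kappa^2)|\ge c(a+|n|)$ when $a+|n|$ is large. Indeed, this follows from $|m|\le C/b$ if $|n|\ge C_1a$ with $C_1$ large, and from Lemma~\ref{Lemma:m}(b) otherwise. The entries of $L$ due to the forcing are $O(1/(a+|n|))$. Hence there is $n_0$ such that, with $\cK=[-n_0,n_0]^2$,
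\begin{equation}
\label{Eqn:Dominant}
|L_{nn}|\ge c,\qquad\sum_{n'\ne n}e^{2|n-n'|}(|L_{nn'}|+|L_{n'n}|)\le\frac{|L_{nn}|}{16},
\qquad\text{if $|n|>n_0$ or $\xi\notin\cK$.}
\end{equation}
The block $L$ splits into parts $L^+$ and $L^-$ which act on even and odd $n$. Let $d^\pm(\kappa,\sigma)$ be the determinants of their Schur complements on $|n|\le n_0$. These are analytic, and
\begin{equation}
\label{Eqn:d}
\|(L^\pm)^{-1}\|_2\le C(1+1/|d^\pm|).
\end{equation}

For $|\xi|=1$ the functional $\zeta^*y=\int\zeta^\dagger m^{-1}y\,dt$ annihilates the range of $L$. Choose a real function $E_1$ and a real functional $B_1$, each involving finitely many odd frequencies, with $\zeta^*E_1=B_1\zeta=1$. Then $\hat L=L+E_1B_1$ is invertible near $\kappa=1$, and
\begin{equation}
\label{Eqn:Woodbury}
L^{-1}=\hat L^{-1}+\hat L^{-1}E_1\,s_1^{-1}B_1\hat L^{-1},\qquad s_1(\kappa):=1-B_1\hat L^{-1}E_1 .
\end{equation}
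At $\kappa=1$ we have $\hat L^{-1}E_1=\zeta$ and $B_1\hat L^{-1}=\zeta^*$. So $s_1(1)=0$, and a perturbation $\dot L$ of $L$ changes $s_1$ by $\zeta^*\dot L\zeta$ to first order. In particular $s_1'(1)=2\mu_1\sigma+\text{const}$. Near $\kappa=0$ we do the same with $E_0=\delta_{n=0}$ and $B_0=E_0^\top$. Since $L(0)$ is diagonal and $L(\xi)=L(0)+O(\kappa^2)$, Lemma~\ref{Lemma:m}(a) gives
\begin{equation}
\label{Eqn:s0}
s_0(\kappa)=m_0g\kappa^2+O(\kappa^4),\qquad \kappa^2L(\xi)^{-1}\to(m_0g)^{-1}E_0B_0\quad\text{as }\kappa\to0 .
\end{equation}

Finally, fix $\kappa\ne0,1$ and let $\sigma\to i\infty$. By Lemma~\ref{Lemma:m}(c) the $D_n$ lie in a sector of opening less than $\pi$ about the negative axis, so $|D_n+\sigma(\kappa^2-1)|\ge c|\sigma|$. Therefore
\begin{equation}
\label{Eqn:LargeSigma}
\|\cL(\kappa)^{-1}\|_2=O(1/|\sigma|),
\end{equation}
and $\cL(\kappa)^{-1}$ is meromorphic in $\sigma\in\C$.

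\subsection{The Perturbation Expansion}
\label{Sec:Pert}

By Lemma~\ref{Lemma:Arith} and \eqref{Eqn:LargeSigma}, the blocks $L(\xi_p)$, $2\le|p|\le20$, are invertible for $\sigma$ outside a discrete set. For such $\sigma$ there are
\begin{equation}
\label{Eqn:u0}
u_0=\sum_{r=1}^{20}\eps^ru^{(r)},\qquad f_0=f_*+\sum_{r=2}^{19}\eps^rf^{(r)},\qquad\|\cF(u_0,f_0)\|_2=O(\eps^{21}),
\end{equation}
with $u^{(r)}$ symmetric and supported in $1\le|p|\le r$. To see this, take $u^{(1)}_p=\zeta$ for $|p|=1$. At order $r\ge2$ the equation at $p=0$ holds by (A4), and those at $|p|\ge2$ are uniquely solvable. At $|p|=1$ the eight solvability conditions coincide by symmetry, and they determine $f^{(r-1)}$ because $\zeta^*\partial_fL\,\zeta=\mu_2\neq0$. We normalize by $B_1u_p^{(r)}=0$ for $|p|=1$. Quadratic terms do not reach $|p|=1$, so $f^{(1)}=0$.

At $(u_0,f_0)$ we have $A(\theta)=\sum_r\eps^rA^{(r)}(\theta)$, where $A^{(r)}_{pp'}=0$ for $|p-p'|>r$, and $A^{(1)}_{pp}=0$. The effect of the pattern on a neutral wave with unit wave vector $\xi\ne\pm k_l$ is measured by
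\begin{equation}
\label{Eqn:w}
w(\xi,\sigma)=\zeta^*\Big[A^{(2)}_{00}(\xi)-\sum_{|p|=1}A^{(1)}_{0p}(\xi)\,L^+(\xi+\xi_p)^{-1}A^{(1)}_{p0}(\xi)\Big]\zeta ,
\end{equation}
which is meromorphic in $\sigma\in\C$.

\begin{Lemma}
\label{Lemma:Twist}
For each such $\xi$, $w(\xi,\sigma)=-\frac32\mu_3\sigma+O(1)$ as $\sigma\to i\infty$. For $\sigma\in(0,g_*)$ outside the discrete set above, $w(\xi,\sigma)$ has a limit $w_0(\sigma)$ as $\xi\to k_1$ on the unit circle. The function $w_0$ extends meromorphically to $\C$ and has the same asymptotics. In particular none of these functions vanishes identically.
\end{Lemma}
\begin{proof}
We use $\cF=\partial_t\eta+m\varpi+\cG_2+\cG_3+\cdots$. The first order pairs $(\eta,\varpi)$ have amplitudes $(\zeta,(g_*+f_*\phi)\zeta)$, independent of $\sigma$. The curvature has no quadratic term. So a second order pair of wavenumber $\kappa>0$ satisfies
\[
m\cL(\kappa)\eta=-y,\qquad\varpi=(g_*+\sigma(\kappa^2-1)+f_*\phi)\eta ,
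\]
where the source $y$ comes from $\cG_2$ and is independent of $\sigma$. This pair stays bounded as $\sigma\to i\infty$, by \eqref{Eqn:LargeSigma} if $\kappa\ne1$, and because $L^+$ is invertible and independent of $\sigma$ if $\kappa=1$. The second order pair with $\kappa=0$ is zero. Thus the terms of third order equal
\[
m\Big[f^{(2)}\phi\,\eta+\frac\sigma2\Div_x\big(|\nabla_x\eta|^2\nabla_x\eta\big)\Big]+O(1),
\]
where $\eta$ is of first order.

The symbol of $\frac12\Div_x(|\nabla_x\eta|^2\nabla_x\eta)$, summed over the six orderings of the unit vectors $(\xi,k,-k)$, is $-(1+2(\xi\cdot k)^2)$. The sum of this over $k=k_1,\dots,k_4$ is $-8$. In the equation for the pattern itself we have $\xi=k_1$, and $(k_1,k_1,-k_1)$ has only three orderings, so the sum is $-8+\frac32$. Applying $\zeta^*$ gives
\[
\mu_2f^{(2)}-\tfrac{13}2\mu_3\sigma=O(1),\qquad w=\mu_2f^{(2)}-8\mu_3\sigma+O(1)=-\tfrac32\mu_3\sigma+O(1).
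\]

Now let $\xi=(\cos\varphi,\sin\varphi)$ with $\varphi\to0$. The only singular term of \eqref{Eqn:w} has $\xi_p=-k_1$. Its source $y$ is analytic in $\varphi$, is even in $\varphi$ by reflection symmetry, and vanishes at $\varphi=0$ because $\cG$ is a divergence. Hence $y/\kappa^2$ has a limit which is independent of $\sigma$. By \eqref{Eqn:s0} the second order pair converges to $c'g^{-1}(1,g+f_*\phi)$, where $c'$ is independent of $\sigma$. This is meromorphic in $\sigma$ and bounded as $\sigma\to i\infty$, so the computation above applies to $w_0$.
\end{proof}

We now fix a compact interval $I\subset(0,g_*)$ on which the blocks $L(\xi_p)$, $2\le|p|\le20$, are invertible and $s_1'(1)w_0\ne0$. Countably many such intervals cover $(0,g_*)$ up to a finite set. Constants may depend on $I$.

\subsection{Small Divisors}
\label{Sec:SD}

For a real cube $Q\subset\R^k$, $k\le2$, of side $r$, let $Q^*\subset\C^k$ be the concentric ball of radius $10r$. We use Cartan's estimate in the following form. For $k=1$ see \cite[\S~11.3]{Levin}, and for $k=2$ apply that case on each line through $z_1$.

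\begin{Lemma}
\label{Lemma:Cartan}
Let $H,t\ge1$. Suppose $G$ is holomorphic on $Q^*$, $|G|\le e^H$, and $|G(z_1)|\ge e^{-H}$ for some $z_1\in Q$. Then $|G|\ge e^{-CHt}$ on $Q$ outside a set of measure $e^{-t}|Q|$, where $C$ is absolute.
\end{Lemma}

Consider a continuous family of functions $G_\omega$, holomorphic near a compact interval, with $\omega$ in a compact set. If none vanishes identically, the lemma gives
\begin{equation}
\label{Eqn:Sublevel}
|\{|G_\omega|<\gamma\}|\le C\gamma^c\qquad\text{on that interval, uniformly in }\omega .
\end{equation}
We apply this to $d^+(\kappa,\cdot)$ away from $\kappa=0$ and to $d^-(\kappa,\cdot)$ away from $\kappa=1$, and we use \eqref{Eqn:Dominant}--\eqref{Eqn:s0} for the remaining $\kappa$. We find that for each $\xi$ and $\gamma>0$, outside a set of $\sigma\in I$ of measure $C\gamma^c$,
\begin{equation}
\label{Eqn:Flat}
\|L^+(\xi)^{-1}\|_2\le\gamma^{-1}\big(1+|\xi|^{-2}\big),\qquad
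\|L^-(\xi)^{-1}\|_2\le\gamma^{-1}\big(1+\big||\xi|-1\big|^{-1}\big).
\end{equation}
We will count resonances with the next lemma, which is proven in Appendix~\ref{App:Count}.

\begin{Lemma}
\label{Lemma:Count}
Let $\cP$ be a real polynomial of degree at most $N\ge1$, and let $T$ be large. Suppose $\Sigma=\{\theta\in\cK\ |\ \cP(\theta)>0\}$ meets every line in a set of measure at most $T^{-2}$. Then for every $\theta\in\R^2$,
\[
\#\{|p|\le T\ |\ \theta+\xi_p\in\Sigma\}\le CN^4T^{3/4}.
\]
\end{Lemma}

\section{Existence of Quasipatterns}
\label{Sec:Exist}

We take $\eps=\tau e^{-\ell}$ with $1\le\tau\le2$, and we use $\lambda=(\tau,\sigma)$ as parameter. By rescaling $\sigma$ we regard $[1,2]\times I$ as a unit square. All statements below hold for sufficiently large $\ell$, and constants do not depend on $\ell$.

\begin{Def}
A site $X$ is \textit{$(\Gamma,\rho,\omega)$--regular} for a matrix $A$ if there is a vector $\psi_X$ with
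\[
\|\psi_X\|_{\rho,X}<\Gamma,\qquad\|A\psi_X-\delta_X\|_{\rho,X}<\omega,
\]
and if there is also such a vector for $A^\top$.
\end{Def}

We call $A\psi_X-\delta_X$ the residual. Regularity persists when $\rho$ is decreased, and a perturbation $A'$ of $A$ changes the residual by at most $\Gamma\|A'\|_\rho$. Unless we say otherwise, the construction for $A^\top$ is identical to that for $A$.

\subsection{The Newton Scheme}
\label{Sec:Newton}

Define $E$ on $\C^9$, and $B$ with values in $\C^9$, by placing $E_0,B_0$ at $p=0$ and $E_1,B_1$ at each of the eight $p$ with $|p|=1$. For $j\ge0$ set
\begin{gather*}
M_j=20\ell\,(3/2)^j,\qquad N_j=M_j^2,\qquad\rho_j=1+\frac4{\log M_j},\\
\Gamma_j=\exp\big((\log M_j)^{200}\big),\qquad r_j=r_{j-1}/\lceil\Gamma_j^2\rceil,\qquad r_{-1}=1 .
\end{gather*}
We call a quantity \textit{tame} at stage $j$ if it is at most $\exp(C(\log M_j)^{201})$. Fixed powers of $\Gamma_{j+1}$ and $1/r_{j+1}$ are tame. Note also that $1/\eps\le e^{M_j/20}$.

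We construct decreasing sets $\Lambda_j$, each a finite (possibly empty) union of disjoint squares of side $r_j$. Each square $Q$ of stage $j$ carries a symmetric pair $(u_j,f_j)$, holomorphic on $Q^*$. Pairs on different squares need not agree. Writing $A_j(\theta)$ for the matrix at $(u_j,f_j)$, and $\hat A_j=A_j+EB$, we require the following.
\begin{itemize}
\item[(N1)] On $Q^*$ we have $Bu_j=\eps(0,1,\dots,1)$ and $\|\cF(u_j,f_j)\|_{\rho_j}\le e^{-M_j}$. If $j\ge1$, then $\|u_j-u_{j-1}\|_{\rho_j}+|f_j-f_{j-1}|\le e^{-0.9M_{j-1}}$.
\item[(N2)] At some point of $Q$, all sites with $|X|\le N_j$ are $(\Gamma_j,\rho_j,\frac14)$--regular for $\hat A_j(0)$.
\end{itemize}
The pair \eqref{Eqn:u0} satisfies (N1) near the whole unit square. In general, once $(u_j,f_j)$ has been defined on the balls of stage $j-1$, we subdivide the squares of that stage and let $\Lambda_j$ consist of the pieces which satisfy (N2).

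Suppose stage $j$ is complete. By Cauchy's estimate, $A_j$ varies by at most $Cr_j/r_{j-1}\le C\Gamma_j^{-2}$ for $\lambda\in Q^*$ and complex $|\theta|\le r_j$. So the vectors $\psi_X$ of (N2) have residuals below $\frac12$ on this whole set. Let $\Psi$ have these columns, let $\Pi$ be the restriction to $|X|\le N_j$, and set $R_j=\Psi(\Pi\hat A_j\Psi)^{-1}\Pi$. This is holomorphic in $(\lambda,\theta)$, and
\begin{equation}
\label{Eqn:R}
\|R_j\|_{\rho_j}\le2\Gamma_j,\qquad\Pi\hat A_jR_j=\Pi .
\end{equation}
Since $(\rho_j-\rho_{j+1})N_j\ge cM_j^2/(\log M_j)^2$, it follows that
\begin{equation}
\label{Eqn:Rerr}
\|(\hat A_jR_j-\Id)z\|_{\rho_{j+1},X}\le e^{-2M_j}\|z\|_{\rho_j,X},\qquad|X|\le N_j/2 .
\end{equation}
The vectors for the transpose give $|y_X|\le\Gamma_j|\hat A_jy|_\infty+\frac12|y|_\infty$ for $|X|\le N_j$. Hence $|y|_\infty\le2\Gamma_j|\hat A_jy|_\infty+e^{-N_j}\|y\|_1$, where the last norm has weight $\rho=1$. Applying this to $y-R_jz$ yields
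\begin{equation}
\label{Eqn:Unique}
|y-R_jz|_\infty\le2\Gamma_j|\hat A_jy-z|_\infty+e^{-M_j}(\|y\|_1+\|z\|_1).
\end{equation}

\begin{Lemma}
\label{Lemma:Step}
On each ball $Q^*$ of stage $j$ there is a symmetric holomorphic pair $(u_{j+1},f_{j+1})$ which satisfies (N1).
\end{Lemma}
\begin{proof}
Average $R_j(0)$ over conjugation by the symmetries of the octagon, by $(-1)^{|X|}$, and by $u_X(\lambda)\mapsto\overline{u_{-X}(\bar\lambda)}$. The result $\bar R_j$ preserves symmetry and still satisfies \eqref{Eqn:R}--\eqref{Eqn:Unique}. For symmetric $y$ the last eight components of $By$ have a common value, which we denote by $B'y$. Put $\beta_j=B'\bar R_j\partial_f\cF(u_j,f_j)$.

Apply \eqref{Eqn:Unique} with $j=0$ to the vector $y$ whose only blocks are $\eps\hat L^{-1}\partial_fL\,\zeta$ at $|p|=1$. This gives $\beta_0=\eps\mu_2+O(\Gamma_0\eps^2)$. Applying it at stage $i<j$ to $y=\bar R_{i+1}\partial_f\cF(u_{i+1},f_{i+1})$ gives $|\beta_{i+1}-\beta_i|\le e^{-0.8M_i}$. Hence $|\beta_j|\ge ce^{-\ell}$, and we may define
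\[
\dot f=-\beta_j^{-1}B'\bar R_j\cF,\qquad z=\cF+\dot f\,\partial_f\cF,\qquad\dot u=-\bar R_jz ,
\]
with $\cF$ evaluated at $(u_j,f_j)$. Then $B'\dot u=0$ and $\|\dot u\|_{\rho_j}+|\dot f|\le C\Gamma_j^2e^{\ell-M_j}\le e^{-0.9M_j}$. By (A4), both $z$ and $A_j(0)\dot u$ vanish at $X=0$. So that component of $\Pi\hat A_j\dot u=-\Pi z$ says that the first component of $B\dot u$ is zero. Thus $B\dot u=0$ and $A_j\dot u=\hat A_j\dot u$. By Taylor's formula and \eqref{Eqn:Rerr}, the pair $(u_j+\dot u,f_j+\dot f)$ has $\|\cF\|_{\rho_{j+1}}\le Ce^{-1.8M_j}\le e^{-M_{j+1}}$.
\end{proof}

This defines every stage. What remains is to show that few squares are discarded.

\subsection{Long Waves}
\label{Sec:Long}

By (A4) and (A5), $A_j(\theta)$ is nearly singular at $\theta=0$ for every $\lambda$. We describe this by the $9\times9$ matrix
\[
S_j(\theta)=\Id-BR_j(\theta)E,\qquad|\theta|\le r_j .
\]
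Let $\Delta_j(\theta)$ be $\det S_j(\theta)$ minus its Taylor polynomial of degree nine at $\theta=0$.

\begin{Lemma}
\label{Lemma:Long}
Let $0<|\theta|\le r_j/2$.
\begin{enumerate}
\item[(a)] On the balls of stage $j$, $|\Delta_j|/|\theta|^{10}$ is tame, and $|\Delta_j-\Delta_i|\le e^{-M_i/2}|\theta|^{10}$ for $i\le j$.
\item[(b)] On these balls $|\det S_j-\Delta_j|\le e^{-M_j/2}$.
\item[(c)] If $\theta$ is real, $|\Delta_0|\ge2e^{-3\ell}|\theta|^{10}$ for $\lambda\in\Lambda_0$ outside a set of measure $Ce^{-\ell/8}$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(a) Taking $y=R_{i+1}E$ in \eqref{Eqn:Unique} gives $|S_{i+1}-S_i|\le e^{-0.8M_i}$ for $|\theta|\le r_{i+1}$. Now use $|S_i|\le C\Gamma_i$ and Cauchy's estimates.

(b) The inversion $\cI$ splits $\C^9$ into a five dimensional even part, which contains the coordinate $p=0$, and a four dimensional odd part. Let $y^l=\eps^{-1}p_lu_j$. The four vectors $By^l$ form a fixed basis of the odd part. From (A3), (A5), (N1), and \eqref{Eqn:Unique} we obtain
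\begin{equation}
\label{Eqn:Ward}
S_j(-\theta)=\cI S_j(\theta)\cI,\qquad R_j(0)EBy^l=y^l,
\end{equation}
up to errors at most $e^{-0.8M_j}$ in the supremum norm. Suppose first that these errors are zero.

By the first identity, the entries of $S_j$ between parts of equal parity are even in $\theta$, and the others are odd. By the second, $S_j(0)$ vanishes on the odd part. Next, $\Pi A_jR_jE=ES_j$, so by (A4) the row $p=0$ of $S_j$ equals $\theta\cdot\cQ'(\theta)R_j(\theta)E$. This row is $O(|\theta|)$, and by \eqref{Eqn:Ward} and (A5) it is $O(|\theta|^2)$ on the odd part. Taking parity into account, the entries vanish at $\theta=0$ at least to the following orders:
\[
\begin{array}{l|cc}
&\text{five even columns}&\text{four odd columns}\\\hline
\text{row }p=0&2&3\\
\text{four other even rows}&0&1\\
\text{four odd rows}&1&2
\end{array}
\]
Extracting the orders $2,0,1$ from the rows and $0,1$ from the columns shows that the determinant vanishes to order $2+4+4=10$.

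In the presence of the errors, the Taylor coefficients excluded by the table are at most $e^{-0.8M_j}$ times a tame factor. The same is then true of the Taylor coefficients of $\det S_j$ of degree at most nine, which proves (b).

(c) For $\theta$ in a fixed neighborhood of zero, the diagonal blocks of $A^{(0)}(\theta)+EB$ with $|p|\le3$ are invertible. So there is a unique quadratic polynomial $Y$ in $\eps$, supported in $|p|\le3$, with $\hat A_0Y=E+O(\eps^3)$. Put $S=\Id-BY$ and write
\[
\det S=P_0(\theta)+\eps P_1(\theta)+\eps^2P_2(\theta)+O(\eps^3).
\]
By the uniqueness of $Y$, the identities used in (b) hold for $Y$ and $S$ modulo $\eps^3$. Hence each $P_i$ is $O(|\theta|^{10})$, and we let $\bar P_i$ be its homogeneous part of degree ten. By \eqref{Eqn:Unique}, $S_0=S+O(\Gamma_0\eps^3)$, so Cauchy's estimates give
\begin{equation}
\label{Eqn:Delta0}
\Delta_0=P_0+\eps P_1+\eps^2P_2+O(e^{-5\ell/2}|\theta|^{10}).
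\end{equation}

We claim that $\bar P_0(e)$ and $\bar P_2(e)$ do not both vanish, for any real unit vector $e$ and any $\sigma\in I$. At $\eps=0$ the matrix $S$ is diagonal, and
\[
P_0=s_0(|\theta|)\prod_{|p|=1}s_1(|\theta+\xi_p|),\qquad\bar P_0(e)=m_0g\,s_1'(1)^8\prod_{l=1}^4(k_l\cdot e)^2 .
\]
By symmetry it remains to consider $e=(0,1)$. Take $\theta=\xi-k_1$ with $\xi=(\cos\varphi,\sin\varphi)$ and small $\varphi\neq0$, and let $\mathbf e\in\C^9$ be the coordinate vector of $k_1$. Solving order by order and using \eqref{Eqn:w}, we find a vector $\psi$, equal at order zero to $\zeta$ in the block of $k_1$, with $A_0(\theta)\psi=\eps^2w(\xi,\sigma)E\mathbf e+O(\eps^3)$. Then $y=B\psi+\eps^2w\mathbf e=\mathbf e+O(\eps)$ satisfies $\psi=Yy$, and so $Sy=\eps^2w\mathbf e$, modulo $\eps^3$. Cramer's rule gives
\[
P_2(\theta)=w(\xi,\sigma)\,s_0(|\theta|)\prod_{|p|=1,\ \xi_p\ne k_1}s_1(|\theta+\xi_p|).
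\]
Here $\theta=\varphi e+O(\varphi^2)$ and $|\theta-k_1|=1+\varphi^2+O(\varphi^4)$. Dividing by $\varphi^{10}$ and letting $\varphi\to0$,
\[
\bar P_2(e)=-w_0\,m_0g\,s_1'(1)^7\prod_{l=2}^4(k_l\cdot e)^2\ne0 .
\]

This proves the claim, and by compactness $|P_0|+|P_2|\ge c|\theta|^{10}$ for small real $\theta$. For each $\sigma$, the main term of \eqref{Eqn:Delta0} is therefore a quadratic polynomial in $\tau$ with a coefficient of size at least $ce^{-2\ell}|\theta|^{10}$. Its modulus exceeds $e^{-9\ell/4}|\theta|^{10}$ outside a set of $\tau$ of measure $Ce^{-\ell/8}$.
\end{proof}

\subsection{A Recursive Lemma}
\label{Sec:Recur}

For a \textit{level} $T\ge\log\ell$, let $[T]$ denote the least $j$ with $M_j\ge T^3$, and put $\varrho(T)=1+1/\log T$. If $[T]\ge1$ then $\varrho(T)\le\rho_{[T]}$, while $A_0$ is bounded for the weight $2$. Thus (N1) gives, on $\Lambda_{[T]}$ and for $\log\ell\le T'\le T$,
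\begin{equation}
\label{Eqn:Levels}
\|A_{[T]}-A^{(0)}\|_{\varrho(T)}\le Ce^{-\ell},\qquad\|A_{[T]}-A_{[T']}\|_{\varrho(T)}\le e^{-T'^3/2}.
\end{equation}
We call a site $(p,n)$ \textit{remote} if $|n|>n_0$ or $\theta+\xi_p\notin\cK$. By \eqref{Eqn:Dominant}, remote sites are $(C,\varrho(T),\frac18)$--regular for $A_{[T]}(\theta)$, with $\psi_X$ a multiple of $\delta_X$.

\begin{Def}
For $\lambda\in\Lambda_{[T]}$, a point $\theta\in\R^2$ is \textit{$T$--good} if the sites $(0,n)$, $|n|\le n_0$, are $(e^T,\varrho(T^2),T^{-10})$--regular for $A_{[T]}(\theta)$. Otherwise it is \textit{$T$--bad}.
\end{Def}

By (A2), the goodness of $\theta+\xi_p$ is a statement about the sites $(p,n)$ of $A_{[T]}(\theta)$. We consider the following property.
\begin{itemize}
\item[$(\mathrm L_T)$] For every $\lambda\in\Lambda_{[T]}$, each line meets the $T$--bad part of $\cK$ in a set of measure at most $\exp(-T^{1/100})$.
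\end{itemize}
For $T\ge\sqrt\ell$ we use the two lower levels
\[
T_1=T^{1/20},\qquad T_0=T_1^{1/100}/10,
\]
and we note that $T_0\ge\log\ell$ and $\log(1/r_{[T]})\le C(\log T)^{201}\le T_0/4$.

\begin{Lemma}
\label{Lemma:Few}
Let $T\ge\sqrt\ell$ and assume $(\mathrm L_{T_0})$. For every $\lambda\in\Lambda_{[T]}$ and $\theta\in\R^2$, all but $T^{4/5}$ of the sites $|X|\le T$ are $(e^{2T_0},\varrho(T),\frac14)$--regular for $A_{[T]}(\theta)$.
\end{Lemma}
\begin{proof}
Fix $X=(0,n)$ with $|n|\le n_0$, and put $\rho'=\varrho(T_0^2)-1/T_0$, so that $\rho'\ge\varrho(T)+1/T_0$. Restrict $A_{[T_0]}(\theta')$, $\theta'\in\cK$, to the box $|X'|\le T_0^3$, which has $O(T_0^{15})$ sites. By (A1), truncating the Chebyshev series in $\theta'$ approximates this restriction within $e^{-5T_0}$, in the norm $\|\cdot\|_{\rho'}$, by a polynomial of degree $CT_0$. Let $\tilde A$ be this polynomial matrix conjugated by the weight $e^{\rho'|X'-X|}$. In the Euclidean norm,
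\[
\mathcal J(\theta'):=\min_\psi\big(|\tilde A\psi-\delta_X|^2+e^{-4T_0}|\psi|^2\big)
=e^{-4T_0}\big((\tilde A\tilde A^*+e^{-4T_0})^{-1}\big)_{XX}.
\]
By Cramer's rule, $\Sigma=\{\theta'\in\cK\ |\ \mathcal J>2T_0^{-20}\}$ is given by one polynomial inequality of degree at most $CT_0^{16}$.

If $\theta'$ is $T_0$--good, restricting $\psi_X$ to the box changes it by at most $Ce^{T_0-T_0^2}$ in $\|\cdot\|_{\rho',X}$, and therefore $\theta'\notin\Sigma$. So $\Sigma$ meets each line in measure at most $\exp(-T_0^{1/100})\le T^{-2}$.

Conversely, let $\theta'\in\cK\setminus\Sigma$. By the Cauchy--Schwarz inequality the minimizer gives a vector with $\|\psi\|_{\rho',X}\le CT_0^{-5/2}e^{2T_0}$, whose residual inside the box is $O(T_0^{-5/2})$. Outside the box, and for the weight $\varrho(T)$, the residual is $O(e^{2T_0-T_0^2})$. By \eqref{Eqn:Levels}, replacing $A_{[T_0]}$ with $A_{[T]}$ adds at most $e^{2T_0-T_0^3/2}$. So $\psi$ has the required properties.

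We apply Lemma~\ref{Lemma:Count} for each $n$, and for the transpose. The number of non--remote sites which fail is at most $CT_0^{64}T^{3/4}\le T^{4/5}$.
\end{proof}

In the next lemma, either $z$ is arclength along a line in the $\theta$--plane and $\lambda\in\Lambda_{[T]}$ is fixed, or $z=\lambda$ and $\theta$ is fixed. In the second case $Q$ must lie in one square of stage $[T]$.

\begin{Lemma}
\label{Lemma:Recur}
Let $T\ge\sqrt\ell$ and assume $(\mathrm L_{T_0})$. Let $Q$ be a cube in the variable $z$ with side between $\frac12e^{-3T_0}$ and $e^{-3T_0}$. Suppose that at some $z_1\in Q$ all the points $\theta+\xi_p\in\cK$ with $|p|\le T$ are $T_1$--good. Then $\theta$ is $T$--good for $z\in Q$ outside a set of measure $e^{-T_1}|Q|$.
\end{Lemma}
\begin{proof}
Write $A(z)=A_{[T]}(\theta)$ and use the weight $\varrho(T)$. Apply Lemma~\ref{Lemma:Few} at the center of $Q$, and let $\mathcal B$ be the set of exceptional sites. For $X\notin\mathcal B$ take the vector $\psi_X$ of that lemma. Since $\|\partial_zA\|\le C/r_{[T]}\le e^{T_0/2}$, its residual stays below $\frac12$ on all of $Q^*$. For $X\in\mathcal B$, the hypothesis and \eqref{Eqn:Levels} provide a vector $\psi_X$ of norm at most $e^{T_1}$ whose residual at $z_1$ is below $\frac12$.

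Let $\Psi$ have these columns, let $\Pi$ now be the restriction to $|X|\le T$, and put $\cM(z)=\Pi A(z)\Psi$. On $Q^*$ we have $\|\cM\|\le Ce^{T_1}$, and the columns outside $\mathcal B$ are within $\frac12$ of those of the identity. So the Schur complement $\cS(z)$ of $\cM$ on $\mathcal B$ is holomorphic on $Q^*$, with $\|\cS\|\le Ce^{T_1}$. At $z_1$ all columns are within $\frac12$ of those of the identity. Since $\cS^{-1}$ is a block of $\cM^{-1}$, we get $\|\cS(z_1)^{-1}\|\le2$. Therefore
\[
|\det\cS|\le e^H\ \text{ on }Q^*,\qquad|\det\cS(z_1)|\ge e^{-H},\qquad H=2T_1T^{4/5}.
\]
By Lemma~\ref{Lemma:Cartan}, $|\det\cS|\ge\exp(-CT^{9/10})$ outside a set of measure $e^{-2T_1}|Q|$.

Fix $X=(0,n)$ with $|n|\le n_0$. Conjugation by the weight $e^{\varrho(T)|X'-X|}$ leaves $\det\cS$ unchanged, and the columns of the conjugated matrix have $\ell^1$ norm at most $Ce^{T_1}$. So Cramer's rule bounds $\cS^{-1}$, and hence $\cM^{-1}$, by $\exp(CT^{9/10})$ as operators for the \textit{weighted} norm $\|\cdot\|_{\varrho(T),X}$. The vector $\psi=\Psi\cM^{-1}\delta_X$ has norm at most $\exp(CT^{9/10})<e^T$, and its residual is supported in $|X'|>T$. For the weight $\varrho(T^2)$ this residual is at most
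\[
\exp\Big(CT^{9/10}-\frac{T-n_0}{2\log T}\Big)<T^{-10}.
\]
Repeating the argument for the transpose at most doubles the exceptional set.
\end{proof}

\subsection{Measure Estimates}
\label{Sec:Meas}

Each of the next three results is proven directly for an initial range of levels, and then by induction from $T_0$ and $T_1$ to $T$.

\begin{Prop}
\label{Prop:Lines}
The property $(\mathrm L_T)$ holds for all $T\ge\log\ell$.
\end{Prop}
\begin{proof}
Let $T\le\sqrt\ell$. On every line the function $d^+d^-$ is analytic, and it is nonzero outside $\cK$. By \eqref{Eqn:Sublevel} and \eqref{Eqn:d}, $\|L(\theta)^{-1}\|_2<e^T$ outside a set of measure $Ce^{-cT}$. We then use the columns of $L(\theta)^{-1}$, whose residuals are at most $Ce^{T-\ell}<T^{-10}$.

Let $T>\sqrt\ell$. By $(\mathrm L_{T_1})$, the set of $\theta$ on a line for which some $\theta+\xi_p\in\cK$ with $|p|\le T$ is $T_1$--bad has measure at most $CT^4e^{-10T_0}$. So every interval of length $e^{-3T_0}$ contains a point $z_1$ as in Lemma~\ref{Lemma:Recur}. Summing over such intervals bounds the measure by $Ce^{-T_1}$.
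\end{proof}

\begin{Prop}
\label{Prop:Det}
Let $T\ge\ell^3$, and let $\theta$ be real with $0<|\theta|\le r_{[T]}/2$. Then $|\Delta_{[T]}(\theta)|\ge e^{-\sqrt T}|\theta|^{10}$ for $\lambda\in\Lambda_{[T]}$ outside a set of measure $\exp(-T^{1/100})$.
\end{Prop}
\begin{proof}
For $T\le\ell^{60}$ this follows from Lemma~\ref{Lemma:Long}(a) and (c). For larger $T$, the exceptional set at level $T_1$ has measure at most $e^{-10T_0}<r_{[T]}^2$. By Lemma~\ref{Lemma:Long}(a), each square of stage $[T]$ thus contains a point where $|\Delta_{[T]}|/|\theta|^{10}\ge\frac12e^{-\sqrt{T_1}}$. Apply Lemma~\ref{Lemma:Cartan} on each square with $H=t=T_1$.
\end{proof}

\begin{Prop}
\label{Prop:Param}
Let $T\ge\ell^3$, and let $\theta\in\cK$ satisfy $|\theta-\xi_p|\ge e^{-\sqrt T}$ for all $|p|\le2T$. Then $\theta$ is $T$--good for $\lambda\in\Lambda_{[T]}$ outside a set of measure $\exp(-T^{1/100})$.
\end{Prop}
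\begin{proof}
Put $j=[T]$. There are three cases.

\medskip\noindent
\textbf{(a.) Long waves.} Suppose $\theta'=\theta-\xi_p$ satisfies $|\theta'|\le r_j/2$ for some $|p|\le2T$. Outside the set of Proposition~\ref{Prop:Det}, Lemma~\ref{Lemma:Long}(b) gives $|\det S_j(\theta')|\ge\frac12e^{-11\sqrt T}$, and so $|S_j(\theta')^{-1}|\le e^{12\sqrt T}$. For $X=(p,n)$ with $|n|\le n_0$, and with all matrices evaluated at $\theta'$, put
\[
z=\delta_X+ES_j^{-1}BR_j\delta_X,\qquad\psi=R_jz .
\]
Then $B\psi=S_j^{-1}BR_j\delta_X$, so $A_j\psi-\delta_X=(\hat A_jR_j-\Id)z$. Since $\varrho(T^2)\le\rho_{j+1}$, the required bounds follow from \eqref{Eqn:R} and \eqref{Eqn:Rerr}. For the transpose let $R_j'$ be the analogue of $R_j$. Evaluating $(R_j'B^\top)^\top\hat A_jR_jE$ in two ways shows that $\Id-E^\top R_j'B^\top=S_j^\top+O(e^{-M_j})$, so the same construction applies.

In the remaining cases $|\theta-\xi_p|>r_j/2$ for all $|p|\le2T$.

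\medskip\noindent
\textbf{(b.) Initial levels, $T\le\ell^{60}$.} Put $\gamma=\exp(-\ell^{3/4})$. Then $\theta$ is at distance at least $\gamma$ from $0$ and from the $\pm k_l$. We may discard finitely many sets of measure $C\gamma^c$, and any fixed power of $1/\gamma$ is $\eps^{-o(1)}$. If $n$ is even, or if $||\theta|-1|\ge e^{-\ell/2}$, we use the $n$--th column of $L^\pm(\theta)^{-1}$. By \eqref{Eqn:Flat} its residual is $O(\eps^{1/2}\gamma^{-C})$.

Now let $n$ be odd and $|\theta-\xi|<e^{-\ell/2}$, where $\xi=\theta/|\theta|$. Restrict $A_j(\theta)=A_0(\theta)+O(\eps^3)$ to the sites with $|p|\le2$ and $|X|$ odd, as (A3) allows. The unperturbed blocks are $L^+$ for $|p|=1$ and $L^-$ for $|p|=0,2$. If $|p|=1$ then $|\xi+\xi_p|\ge\gamma/2$. If $|p|=2$ then $\xi_p=k+k'$ for two vertices of the octagon, and $|\xi+\xi_p|^2-1=\xi_p\cdot(2\xi+\xi_p)$. This is a trigonometric polynomial of degree one in the angle of $\xi$, with zeros $-k$ and $-k'$, so its modulus is at least $c\gamma^2$. By \eqref{Eqn:Flat} we may assume that all these blocks with $p\ne0$ have inverses bounded by $\gamma^{-C}$, at $\xi$ and hence at $\theta$.

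The Schur complement on $p=0$ is then $L^-(\theta)$, plus $\eps^2$ times the bracket in \eqref{Eqn:w}, plus $O(\eps^{5/2}\gamma^{-C})$. We invert it as in \eqref{Eqn:Woodbury}, and the scalar which replaces $s_1$ is
\begin{equation}
\label{Eqn:Scalar}
s_1(|\theta|)+\tau^2e^{-2\ell}w(\xi,\sigma)+O(\eps^{5/2}\gamma^{-C}).
\end{equation}
The product $w\prod_{|p|=1}d^+(|\xi+\xi_p|,\sigma)$ is analytic in $\sigma\in I$ and in the angle of $\xi$. By Lemma~\ref{Lemma:Twist} it can vanish identically in $\sigma$ only at the eight vertices. We divide out these zeros, which have finite order, and apply \eqref{Eqn:Sublevel}. This gives $|w|\ge\gamma^C$ outside a set of $\sigma$ of measure $C\gamma^c$. Since $s_1$ does not depend on $\tau$, the modulus of \eqref{Eqn:Scalar} is then at least $\gamma^{C}\eps^2$, with a larger $C$, outside a set of $\tau$ of measure $C\gamma$.

Consequently the $(p,0)$ block of the inverse of the restricted matrix is $O(\gamma^{-C}\eps^{|p|-2})$. The part of $A_j$ which leads from $p$ to $|p'|\ge3$ is $O(\eps^{3-|p|})$. So the column $(0,n)$ of this inverse has norm at most $\eps^{-3}<e^T$, and its residual is $O(\eps\gamma^{-C})<T^{-10}$.

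\medskip\noindent
\textbf{(c.) Higher levels, $T>\ell^{60}$.} Since $r_j/2\ge e^{-\sqrt{T_1}}$, each point $\theta+\xi_p\in\cK$ with $|p|\le T$ satisfies the hypothesis at level $T_1$. By induction all of them are $T_1$--good outside a set of measure $CT^4e^{-10T_0}<\frac14e^{-6T_0}$. Divide the squares of stage $j$ into squares of the size required in Lemma~\ref{Lemma:Recur}. Each contains a point $z_1$ as in that lemma, so the $T$--bad parameters have total measure at most $e^{-T_1}$.
\end{proof}

\subsection{The Existence Theorem}
\label{Sec:Main}

We can now prove our main result.

\begin{Thm}
\label{Thm:Main}
Let $(\nu,h,\phi,g_*,f_*)$ be a nondegenerate subharmonic neutral point. For almost every $\sigma\in(0,g_*)$, with $g=g_*-\sigma$, there is a measurable set $\mathcal E\subset(0,1)$ with
\[
\lim_{r\to0}\frac{|\mathcal E\cap(0,r)|}{r}=1
\]
and the following property. For every $\eps\in\mathcal E$ there is a real forcing amplitude $f=f_*+O(\eps^2)$ for which \eqref{Eqn:NS} has a smooth, $2\pi$--periodic in time, laterally quasiperiodic solution. Its surface is an eightfold quasipattern, and
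\[
\eta(x,t)=2\eps\,\zeta(t)\sum_{l=1}^4\cos(k_l\cdot x)+O(\eps^2)
\]
uniformly on $\R^2\times\R$.
\end{Thm}
\begin{proof}
We claim that the points of $\Lambda_{j-1}$ (the unit square, if $j=0$) at which the regularity in (N2) fails have measure at most $M_j^{-4}$.

Suppose first that $\log M_j\le\sqrt\ell$. By Lemma~\ref{Lemma:Arith} and \eqref{Eqn:Flat}, with $\gamma$ a large negative power of $N_j$, we have $\|L(\xi_p)^{-1}\|_2\le N_j^C$ for all $2\le|p|\le N_j$ outside a set of measure $M_j^{-4}$. The blocks of $A^{(0)}(0)+EB$ with $|p|\le1$ have bounded inverses. The columns of all these inverses have norm less than $\Gamma_j$, and their residuals are at most $Ce^{-\ell}N_j^C<\frac14$.

Suppose next that $\log M_j>\sqrt\ell$. For $|X|\le N_{j-1}/2$ we take $\psi_X=R_{j-1}(0)\delta_X$, which is admissible by \eqref{Eqn:R}, \eqref{Eqn:Rerr}, and (N1). For the other sites put $T=\log\Gamma_j\ge\ell^{100}$, and note that $[T]<j$. A site which is not remote has $|p|>2T$. By Lemma~\ref{Lemma:Arith},
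\[
|\xi_p-\xi_{p'}|\ge(2N_j)^{-1}\ge e^{-\sqrt T},\qquad|p'|\le2T .
\]
By Proposition~\ref{Prop:Param}, all these $\xi_p$ are $T$--good outside a set of measure
\[
CN_j^4\exp\big(-(\log M_j)^2\big)\le M_j^{-4}.
\]
Each site with $N_{j-1}/2<|X|\le N_j$ is then $(\Gamma_j,\varrho(T^2),\frac18)$--regular for $A_{[T]}(0)$. We pass to the weight $\rho_j\le\varrho(T^2)-1/T$. Replacing $A_{[T]}$ by $A_j$ adds at most $e^{T-T^3/2}$ to the residual. The term $EB$, which involves only boundedly many sites near the origin, adds at most $Ce^{T-|X|/T}$. Both are small, and the claim follows.

A square is discarded only if all of its points fail. Hence $\Lambda_\infty=\bigcap_j\Lambda_j$ omits a set of measure at most $\sum_jM_j^{-4}\le C\ell^{-4}$. For $\lambda\in\Lambda_\infty$, (N1) shows that $(u_j,f_j)$ converges, for the weight $\rho=1$, to a symmetric zero of $\cF$ which differs from $(u_0,f_0)$ by $O(\eps^{18})$. The surface therefore has an analytic envelope and the stated expansion.

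Theorem~\ref{Thm:Anal} gives $(v,q)$, analytic in $(\alpha,t)$ with values in $H^2(-h,0)\times H^1(-h,0)$. The flattened equations can be solved for $\partial_y^2v_\parallel$, $\partial_yv_3$, and $\partial_yq$, so $(v,q)$ is smooth in $y$ as well. Undoing the change of variables gives a solution of \eqref{Eqn:NS}.

Finally, let $\ell$ run through the large integer multiples of $\log2$, and let $e_\ell(\sigma)$ be the measure of the set of omitted $\tau$. Since $\int_I\sum_\ell e_\ell\,d\sigma<\infty$, we have $e_\ell(\sigma)\to0$ for almost every $\sigma\in I$, which is the density statement. Countably many intervals $I$ cover almost all of $(0,g_*)$.
\end{proof}

Together with Proposition~\ref{Prop:Cos} this gives the following.

\begin{Cor}
\label{Cor:Main}
Let $\phi=\cos2t$, let $h>0$ be arbitrary, and let $0<|g_*-\coth h|<c$. For all sufficiently small $\nu>0$, and almost every $\sigma\in(0,g_*)$ with $g=g_*-\sigma$, the problem \eqref{Eqn:NS} has the family of eightfold quasipatterns described in Theorem~\ref{Thm:Main}.
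\end{Cor}

\begin{Rk}
We make no claim about the stability of these solutions, or about the omitted values of $\eps$ and $\sigma$. The proof also does not cover tenfold and twelvefold patterns. Their basic wave vectors are rationally dependent, so Lemma~\ref{Lemma:Long} would involve further phases which are not protected by translation invariance.
\end{Rk}

\appendix

\section{Proof of the Elliptic Estimate}
\label{App:Ell}

\begin{proof}[Proof of Theorem~\ref{Thm:Ell}]
We write primes for $\partial_y$ and $\mathcal D=[F,H]$. In (a.) and (b.) the wave vector is real.

\medskip\noindent
\textbf{(a.) Velocity.} The weak form of \eqref{Eqn:Stokes} is
\begin{equation}
\label{Eqn:Weak}
in(v,\chi)+2\nu(\DD v,\DD\chi)=(F,\chi)+H\cdot\overline{\chi(0)},
\end{equation}
for all divergence free waves $\chi\in H^1$ of the same frequency with $\chi(-h)=0$. Korn's inequality on the fixed box $(0,1)^2\times(-h,0)$, for fields which vanish on the bottom, gives
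\begin{equation}
\label{Eqn:Korn}
a\|v\|+\|v'\|\le C\|\DD v\|
\end{equation}
uniformly in $\xi$. The Lax--Milgram theorem provides a unique weak solution. The equations are ordinary differential equations in $y$, so $v\in H^2$ and there is a unique pressure $q\in H^1$. Take $\chi=v$, separate real and imaginary parts, and use $|v(0)|\le Cb^{-1/2}(b\|v\|+\|v'\|)$. This gives
\[
b^2\|v\|+b\|v'\|\le C\mathcal D .
\]

\noindent
\textbf{(b.) Pressure.} Since $v_3''=-i\xi\cdot v_\parallel'$, we have $\|v_3''\|\le C\mathcal D$. The vertical equation then gives $\|q'\|\le C\mathcal D$, and $q(0)=2\nu v_3'(0)-H_3$ gives $\|q\|\le C\mathcal D$. The horizontal equation says that $\|i\xi q-\nu v_\parallel''\|\le C\mathcal D$. So $\|v_\parallel''\|\le CZ$, where $Z=|\xi|\|q\|+\mathcal D$. Pairing that equation with $i\xi q$ and integrating by parts,
\[
|\xi|^2\|q\|^2\le C\mathcal DZ+C|\xi|\|v_\parallel'\|\|q'\|+C|\xi|\sup|v_\parallel'|\sup|q| .
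\]
The middle term is at most $C\mathcal D^2$. The last is at most
\[
C\big(|\xi|\|v_\parallel'\|\,\|v_\parallel'\|_{H^1}\big)^{1/2}\big(|\xi|\|q\|\,\|q\|_{H^1}\big)^{1/2}\le C\mathcal DZ .
\]
Hence $Z\le C\mathcal D$, which completes the estimate for real $\xi$.

\medskip\noindent
\textbf{(c.) Complex wave vectors.} Let $\xi=\xi^0+\vartheta$ with $\xi^0$ real, and substitute
\[
v=\tilde v-ie_3\,\vartheta\cdot\int_{-h}^y\tilde v_\parallel\,dy .
\]
Then $v$ is divergence free for $\xi$ exactly when $\tilde v$ is divergence free for $\xi^0$. In the unknowns $(\tilde v,q)$ the operator \eqref{Eqn:Stokes} is a polynomial in $\vartheta$, and it differs from its value at $\vartheta=0$ by $O(|\vartheta|)$ in our norms, uniformly in $(\xi^0,n)$. A Neumann series finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lemma:m}]
Here $F=0$ and $H=-e_3$, so $|m|\le Cb^{-3/2}[v,q]\le C/b$. Taking $\chi=v$ in \eqref{Eqn:Weak},
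\begin{equation}
\label{Eqn:Energy}
\bar m=in\|v\|^2+2\nu\|\DD v\|^2 .
\end{equation}
For $\kappa>0$ we next take $\chi_3=(1+y/h)^2e^{\kappa y}$ and $\chi_\parallel=i\xi\chi_3'/\kappa^2$, and obtain
\begin{equation}
\label{Eqn:Test}
1\le|n|\|v\|\|\chi\|+2\nu\|\DD v\|\|\DD\chi\| .
\end{equation}
Thus $v\ne0$ and $\Re m>0$. For $\kappa\le1$ we have $\|\DD\chi\|\le C/\kappa$, so $m(\kappa,0)\ge c\kappa^2$, which gives (a). For $\kappa\ge1$ we have $\kappa\|\chi\|+\|\DD\chi\|\le C\kappa^{1/2}$. If $|n|\le C_1\kappa$, then \eqref{Eqn:Test} and \eqref{Eqn:Korn} give $1\le C\kappa^{1/2}\|\DD v\|$, which is (b). For fixed $\kappa$ and $n\neq0$, \eqref{Eqn:Energy} and \eqref{Eqn:Test} give $1\le C(\kappa)|n||m|$, so $|D_n|\le C(\kappa)n^2$.

Let $\Phi$ be the harmonic wave with amplitude $\cosh(\kappa(y+h))/\cosh(\kappa h)$. Every test field satisfies $\chi_3(0)=(\chi,\nabla\Phi)$, and $\|\nabla\Phi\|^2=\kappa\tanh\kappa h$. Therefore $|m|^2\le\kappa\tanh(\kappa h)\|v\|^2$. Since $\Re D_n=-n^2\|v\|^2/|m|^2$, this completes (c).

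For (d) let $\kappa=n=1$. By \eqref{Eqn:Energy} and $|m|\le\|v\|$, both $\|v\|$ and $\nu\|\DD v\|^2$ stay bounded as $\nu\to0$. By \eqref{Eqn:Weak}, any weak limit $v^0$ satisfies $(iv^0+\nabla\Phi,\chi)=0$ for all test fields. Both $v^0$ and $\nabla\Phi$ lie in the $L^2$ closure of the test fields. For $\nabla\Phi$, one approximates the horizontal part and integrates to find the vertical part. Hence $v^0=i\nabla\Phi$, and $m=-(v,\nabla\Phi)\to-i\tanh h$.
\end{proof}

\section{Proof of Lemma~\ref{Lemma:Count}}
\label{App:Count}

\begin{proof}
We may assume $\cP\not\equiv0$. Put $\omega=T^{-3/4}$. Since $\Sigma$ contains no segment of length $2T^{-2}$, each of its points is within $2T^{-2}$ of a zero of $\cP$ in $\cK$. We claim that these zeros can be covered by $CN^3/\omega$ rectangles of size $C\omega\times C\omega^2$.

It suffices to treat a factor $\cP_1$ of degree $N_1$ which is irreducible over $\R$, and the case $N_1=1$ is clear. Let $N_1\ge2$. If a directional derivative of $\cP_1$ vanishes identically, then $\cP_1$ is an irreducible polynomial in one variable and has no real zeros. Otherwise, by B\'ezout's theorem, $\cP_1$ has at most $N_1^2$ zeros in common with each directional derivative, and at most $N_1$ zeros on each line.

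Choose $\lceil1/\omega\rceil$ equally spaced directions, including the vertical one, and divide $\cK$ by $O(1/\omega)$ horizontal and vertical lines, including its sides, into cells of side at most $\omega$. Mark the zeros of $\cP_1$ which lie on these lines, and those at which the derivative in one of the chosen directions vanishes. Cut the horizontal axis at the abscissae of the $O(N_1^2/\omega)$ marked points and at the vertical lines. Over each cut there are at most $N_1$ zeros. Over each remaining interval the zeros in $\cK$ form at most $N_1$ smooth graphs. Each graph lies in one cell and its tangent turns by at most $\pi\omega$, so it lies in a rectangle of the required size. This proves the claim.

Since $T^{-2}\le\omega^2$, the set $\Sigma$ is covered by $CN^3T^{3/4}$ rectangles of area $CT^{-9/4}$. By Lemma~\ref{Lemma:Arith}, three of the points $\theta+\xi_p$, $|p|\le T$, are either collinear or span a triangle of area at least $cT^{-2}$. So those in one rectangle are collinear. A line meets $\Sigma$ in at most $N+1$ intervals, each of length at most $T^{-2}$, while our points are at least $1/(2T)$ apart. Each rectangle therefore contributes at most $N+1$ points.
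\end{proof}

\end{document}
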